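\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\mr}{\mathrm}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\af}{\mathrm{aff}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tH}{\tilde{\mathsf H}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}

\begin{document}

\title[Reduction to unipotent Hecke algebras]{Reduction to unipotent Hecke algebras\\
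for arbitrary reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field $F$. We prove
that the Hecke algebra of every Bernstein block of $G$ is a twisted crossed product of the
Hecke algebra of a unipotent Bernstein block of another reductive $F$-group. This confirms
Lusztig's conjecture on the parameters of these algebras. Nothing is assumed about the
ramification of $G$, the characteristic of $F$ or its residual characteristic.

The main step is the construction of finite reductive groups which replace the parahoric
quotients of the twisted Levi subgroups of the tame theory.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field whose residue field $k$ has characteristic $p$ and
cardinality $q$. Let $G = \mc G (F)$, where $\mc G$ is a connected reductive $F$-group. The
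category of smooth complex $G$-representations is the product of its Bernstein blocks
$\Rep (G)_{\mf s}$. If $(J,\rho)$ is an $\mf s$-type in the sense of \cite{BuKu1}, then
$\Rep (G)_{\mf s}$ is the module category of the Hecke algebra $\mc H (G,J,\rho)$.

The best understood blocks are the unipotent ones, whose types come from cuspidal unipotent
representations of reductive quotients of parahoric subgroups. Their Hecke algebras were
determined by Morris \cite{Mor} and Lusztig \cite{LusUni}. Work of Lusztig and of Feng, Opdam
and Solleveld, completed in \cite{SolRam}, provides a local Langlands correspondence for all
unipotent representations and computes their formal degrees. In \cite{SolRam} ramified groups
are handled by showing that each of their unipotent Hecke algebras already occurs for a
companion group which splits over the maximal unramified extension $F_\nr$.

Much of the interest in unipotent representations comes from the expectation that this is an
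instance of a general principle. Lusztig \cite{LusOpen} conjectured that the affine Hecke
algebra of an arbitrary Bernstein block has the same parameters as that of some unipotent
block. Solleveld \cite{SolPar} made this precise and checked it in many cases, using
\cite{Hei,SolEnd}. Non-singular blocks of depth zero are treated in \cite{SoXu}. The most
general result in the literature is due to Ohara \cite{Oha}. He proved the conjecture for the
Hecke algebras of depth-zero types. With \cite{KiYu,Fin,AFMO1,AFMO2} he deduced it for all
blocks, provided that $\mc G$ splits over a tame extension and $p$ does not divide the order of
the Weyl group.

These conditions are essential to that method. They guarantee that a block of positive depth
comes from a depth-zero block of a twisted Levi subgroup; see \cite{FiKa} for a recent account.
For small $p$, types have been constructed for inner forms of $GL_n$ \cite{BuKu2,SeSt} and, when
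$p \neq 2$, for classical groups \cite{MiSt,SkYe}. In relative rank one there is the result
of Weissman \cite{Wei} on supercuspidal representations. None of this applies to a group like
$E_8 (\Q_2)$, which has no known substitute for the twisted Levi subgroups. In this paper we
prove Lusztig's conjecture without any condition.

\begin{thmintro}\label{thm:A}
Let $\mc G$ be a connected reductive $F$-group and let $\mf s = [L,\pi_L]_G$ be an inertial
equivalence class for $G$. There exist
\begin{itemize}
\item an $\mf s$-type $(J,\rho)$,
\item a simply connected semisimple $F$-group $\mc G'$ which splits over $F_\nr$, a parahoric
subgroup $P_{\mf f}$ of $G' = \mc G' (F)$ and a cuspidal unipotent representation $\sigma'$
of $P_{\mf f}$,
\item a group $\Omega$, acting on the affine Hecke algebra $\mc H (G',P_{\mf f},\sigma')$ by
diagram automorphisms, and a $2$-cocycle $\natural$ of $\Omega$,
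\end{itemize}
with the following properties.
\enuma{
\item There is an algebra isomorphism
\[
\mc H (G,J,\rho) \cong \mc H (G',P_{\mf f},\sigma') \rtimes \C [\Omega,\natural] ,
\]
which respects the standard traces and involutions.
\item $\ind_J^G \rho$ is isomorphic to Bernstein's progenerator
$I_Q^G (\ind_{L^1}^L \pi_L^1)$ of $\Rep (G)_{\mf s}$.
}
\end{thmintro}

Here $Q$ is a parabolic subgroup with Levi factor $L$, the group $L^1$ is generated by the
compact subgroups of $L$, and $\pi_L^1$ is an irreducible constituent of $\pi_L |_{L^1}$. Part (b)
shows that the algebra in part (a) is intrinsic to the block. Part (a) is Lusztig's conjecture
in the form used in \cite{Oha}, that is, in terms of the Iwahori--Matsumoto presentation. We do
not discuss the translation to the labels of \cite{SolPar}.

By Clifford theory, Theorem \ref{thm:A} transfers information from unipotent representations
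to all representations. Here is one example.

\begin{corintro}\label{cor:B}
Suppose that $G$ has compact centre and that $\pi \in \Irr (G)_{\mf s}$ is square-integrable.
Then $\Omega$ is finite. The $\mc H (G',P_{\mf f},\sigma')$-module $\Hom_J (\rho,\pi)$ is
semisimple, say of length $m_\pi$, and each of its constituents corresponds to a
square-integrable unipotent $G'$-representation $\pi'$ with
\[
\mr{fdeg}(\pi) = \frac{\dim (\rho) \, \mr{vol}(P_{\mf f})}{|\Omega| \dim (\sigma') \, \mr{vol}(J)}
\; m_\pi \; \mr{fdeg}(\pi') .
\]
\end{corintro}

The first factor depends only on $\mf s$. By \cite{FOS} the last factor is given by the adjoint
$\gamma$-factor of an unramified L-parameter.

Let us describe the proof. Its central point is that the reductive quotients of the parahoric
subgroups of a twisted Levi subgroup have analogues for every $G$, even when the twisted
Levi subgroup itself does not.

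In Sections \ref{sec:split} and \ref{sec:convex} we attach to an irreducible $G$-representation
an affine subspace $X$ of an apartment and representations $\theta_x$ of the groups $G_{x,0+}$,
for $x \in X$. They are found by lowering the level of a system of idempotents on the building,
of the kind introduced by Meyer and Solleveld \cite{MeSo}. The individual $\theta_x$ come from
the variant of parabolic induction for compact groups studied by Dat \cite{Dat} and by Crisp,
Meir and Onn \cite{CMO}. The convexity argument in Proposition \ref{prop:core} was suggested by
the work of Kleiner and Leeb \cite{KlLe} on top-dimensional flats in convex sets.

In Section \ref{sec:finite} we show that the stabilizer of $\theta_x$ in $G_{x,0}/G_{x,0+}$
determines a semisimple algebraic $k$-group $\ms H_x$. Algebraicity is proved by counting points
over unramified extensions, to which we pass with the Glauberman correspondence. Moving $x$
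inside $X$ then becomes Harish-Chandra restriction for $\ms H_x$.

Section \ref{sec:Hecke} constructs $(J,\rho)$ and a presentation of its Hecke algebra, following
the pattern of \cite{Mor,AFMO1}. In Section \ref{sec:match} we apply Lusztig's Jordan
decomposition to the groups $\ms H_x$, as Ohara does for parahoric quotients. We have no ambient
$p$-adic group for the $\ms H_x$, so we glue the resulting finite Dynkin diagrams by hand and prove
that the outcome is an affine diagram. As in \cite{SolRam}, the arrows of that diagram play no
role, and therefore $\mc G'$ can be taken $F_\nr$-split.

The construction is not explicit. It does not determine $\natural$, and it does not identify
$\mc G'$ in terms of the Langlands parameters of the block.

\section{Split representations and flats}
\label{sec:split}

For an open subgroup $K \subset G$, let $\mc H (K)$ be its convolution algebra of locally
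constant compactly supported functions. For a compact subgroup $K$ and $\theta \in \Irr (K)$,
let $e_\theta$ be the idempotent which projects onto $\theta$-isotypic parts. For trivial $\theta$
we write $e_K$. For idempotents, $a \leq b$ means $ab = ba = a$. We say that
$\theta \in \Irr (K)$ and $\theta' \in \Irr (K')$ \emph{meet} if
$\Hom_{K \cap K'}(\theta,\theta') \neq 0$. When $K$ and $K'$ are open, this is equivalent to
$e_\theta e_{\theta'} \neq 0$.

Let $\mc B$ be the reduced Bruhat--Tits building of $G$. We write $G_x$ for the stabilizer of
$x \in \mc B$, $G_{x,0}$ for the parahoric subgroup and $G_{x,t}$ for the Moy--Prasad groups.
By a \emph{level} we mean a real number $t > 0$ or a symbol $t = s+$ with $s \geq 0$.

Let $M$ be a Levi subgroup of $G$ and let $A_M$ be its maximal split central torus. Put
$\mf a_M = (X_* (A_M) / X_* (A_G)) \otimes \R$. The apartments of the maximal split tori of $M$
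will be called apartments of $M$. Their union $\mc B_M$ is closed in $\mc B$, and $\mf a_M$ acts
on it by translations. A parabolic subgroup $P = MU$ has an opposite $\bar P = M \bar U$ and
determines an open cone $\mf a_P^+ \subset \mf a_M$. The vectors in these cones are called regular.
Every $v \in \mf a_M$ determines a parabolic subgroup $L_v U_v$ with $L_v \supset M$.

A compact subgroup $K \subset G$ is \emph{$M$-decomposed} if, for all $P = MU$ and $P' = MU'$,
\[
K = (K \cap \bar U)(K \cap M)(K \cap U) \quad \text{and} \quad
K \cap U' = (K \cap U' \cap \bar U)(K \cap U' \cap U) .
\]
Such factorizations are unique, so an intersection of two $M$-decomposed groups is
$M$-decomposed. We use the following standard facts \cite{MoPr,KaPr}. No commutator relations
and no Moy--Prasad isomorphism are needed.
\begin{enumerate}[(F1)]
\item For $x \in \mc B_M$ and a level $t$, the group $G_{x,t}$ is $M$-decomposed, and
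$G_{x,t} \cap M$ depends only on $x + \mf a_M$. The group $G_{x,t} \cap U$ is generated by the
affine root groups $U_\psi \subset U$ with $\psi (x) \geq t$. The last two claims also hold for
$t = 0$, and $G_{x,0} \cap U = G_x \cap U$.
\item If $(y,t)$ is close to $(x,s)$ in $\mc B \times \R_{\geq 0}$, then
$G_{x,s+} \subset G_{y,t+} \subset G_{y,t} \subset G_{x,s}$. The group $G_{x,0+}$ fixes a
neighbourhood of $x$.
\end{enumerate}
By (F1), moving $x$ along a vector in the closure of $\mf a_P^+$ enlarges $G_{x,t} \cap U$ and
shrinks $G_{x,t} \cap \bar U$. In particular, for every level $t$,
\begin{equation}\label{eq:prod}
G_{z,t} = (G_{z,t} \cap G_{x,t})(G_{z,t} \cap G_{y,t}) \qquad \text{if } z \in [x,y] .
\end{equation}

Let $K$ be $M$-decomposed and $\theta \in \Irr (K)$. We abbreviate the space of
$(K \cap U)$-fixed vectors to $\theta^U$. We call $\theta$ \emph{$M$-split} if $\theta^U \neq 0$
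and $\theta^{\bar U} \neq 0$ for some $P = MU$. Most of the next lemma can be found in
\cite{Dat,CMO}.

\begin{lem}\label{lem:split}
Let $K$ and $K'$ be $M$-decomposed.
\enuma{
\item If $\theta \in \Irr (K)$ is $M$-split, then $e_{K \cap U'} : \theta^U \to \theta^{U'}$ is
an isomorphism of irreducible $(K \cap M)$-representations, for all $P$ and $P'$. The map
$\theta \mapsto \theta^U$ is a bijection from the set of $M$-split representations to
$\Irr (K \cap M)$. We denote its inverse by $i_K$.
\item If $K' \subset K$ and $\sigma'$ occurs in $\sigma |_{K' \cap M}$, then $i_{K'}(\sigma')$
occurs in $i_K (\sigma)$. For general $K'$, the representations $i_K (\sigma)$ and
$i_{K'}(\sigma')$ meet whenever $\sigma$ and $\sigma'$ meet.
\item Suppose that $K \cap M = K' \cap M$, $K \cap U \subset K'$ and $K' \cap \bar U \subset K$.
Let $\theta \in \Irr (K)$ with $\theta^{\bar U} \neq 0$, and let $\theta' \in \Irr (K')$. Then
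restriction $\Hom_{K \cap K'}(\theta,\theta') \to
\Hom_{K \cap M}(\theta^{\bar U},\theta'^{\bar U})$ is injective.
}
\end{lem}
\begin{proof}
(a) Let $\sigma,\sigma' \in \Irr (K \cap M)$. Since $K = (K \cap P)(K \cap \bar P)$,
\[
\Hom_K \big( \ind_{K \cap P}^K \sigma, \ind_{K \cap \bar P}^K \sigma' \big) \cong
\Hom_{K \cap M}(\sigma,\sigma') .
\]
So these two representations are disjoint unless $\sigma \cong \sigma'$. In that case they have
exactly one common constituent $\theta$, and it has multiplicity one in both. This gives the
bijection for one fixed $P$. The nonzero intertwiner is averaging over $K \cap \bar U$, so
$e_{K \cap U} e_{K \cap \bar U}$ and its adjoint are nonzero on $\theta$. For any $P'$ we have
\[
e_{K \cap \bar U} \, e_{K \cap U'} \, e_{K \cap U} = e_{K \cap \bar U} \, e_{K \cap U} .
\]
Hence $e_{K \cap U'}$ is injective on $\theta^U$. The same holds for $\bar U'$, so
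$\theta^{U'}$ is irreducible by the first part.

(b) The operator $e_{K \cap \bar U} e_{\sigma'} e_{K \cap U}$ is nonzero on $i_K (\sigma)$. It
factors through $e_{K' \cap \bar U} e_{\sigma'} e_{K' \cap U}$, which kills all irreducible
$K'$-representations except $i_{K'}(\sigma')$. For the second claim, apply this to $K \cap K'$.

(c) The space $\theta$ is spanned by the translates of $\theta^{\bar U}$ under
$K \cap P \subset K \cap K'$.
\end{proof}

A \emph{pair of level $t$} is a couple $(x,\theta)$ with $x \in \mc B$ and
$\theta \in \Irr (G_{x,t})$. Let $x \in \mc B_M$, $X = x + \mf a_M$ and
$\sigma \in \Irr (G_{x,t} \cap M)$. We call the family of pairs
\[
(y,\theta_y), \qquad y \in X, \quad \theta_y = i_{G_{y,t}}(\sigma) ,
\]
a \emph{flat of level $t$} for $M$, or a $d$-flat if $d = \dim X$. Any two pairs on a flat meet,
by Lemma \ref{lem:split}.b.

Let $L \supset M$ be another Levi subgroup. Then $\theta_y$ is also $L$-split. The corresponding
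representation $\theta_{L,y}$ of $G_{y,t} \cap L$ is $M$-split and corresponds to $\sigma$, so it
depends only on $y + \mf a_L$. Thus the restriction of the flat to $y + \mf a_L$ is a flat for $L$.

\section{Convex systems of idempotents}
\label{sec:convex}

Let $r \in \R_{>0}$. A \emph{system of level $r$} is a family $e = (e_x)_{x \in \mc B}$ of
idempotents $e_x \in \mc H (G_{x,r})$ such that
\begin{enumerate}[(S1)]
\item $g e_x g^{-1} = e_{gx}$ for all $g \in G$,
\item $e_x e_z e_y = e_x e_y$ whenever $z \in [x,y]$,
\item $e_y \leq e_x$ for all $y$ close enough to $x$.
\end{enumerate}
By (S1), $e_x$ is central in $\mc H (G_x)$. A pair $(x,\theta)$ of level $t \leq r$
\emph{belongs to $e$} if $e_\theta \leq e_x$. A flat belongs to $e$ if all its pairs do. For a pair
which belongs to $e$ we put
\[
\supp (\theta) = \{ y \in \mc B : e_y e_\theta \neq 0 \} .
\]
Its \emph{rank} is the largest dimension of the affine span of $\supp (\theta) \cap \mc A$, where
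$\mc A$ runs through the apartments that contain $x$.

\begin{lem}\label{lem:rank}
Let $(x,\theta)$ belong to $e$.
\enuma{
\item The set $\supp (\theta)$ is star-shaped with centre $x$. Its intersection $T_\theta$ with a
small ball around $x$ is convex, and $e_\theta \leq e_y$ for all $y \in T_\theta$.
\item Two pairs which belong to $e$ and meet have the same rank.
\item Suppose that $(x,\theta)$ has rank at most $d$ and lies on a $d$-flat over $X$ which belongs
to $e$. Then $\supp (\theta) \cap \mc A = X$ for every apartment $\mc A \supset X$.
}
\end{lem}
\begin{proof}
(a) For $z \in [x,y]$, (S2) gives $e_y e_\theta = e_y e_z e_\theta$. That is the first claim. Let
$y$ be close to $x$. By (F2), $G_{y,r} \subset G_{x,t} \subset G_y$. So $e_y$ is central in
$\mc H (G_{x,t})$ and acts on $\theta$ as $0$ or $1$. If $e_y$ and $e_{y'}$ both act as $1$, then by
(S2) so does $e_z$ for every $z \in [y,y']$.

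(b) Let $(x,\theta)$ have rank $j$ and meet $(x',\theta')$. By (a), $T_\theta$ contains a convex set
$D$ of dimension $j$ which lies in a single facet. For $y \in D$ we have
$e_\theta e_y e_{\theta'} = e_\theta e_{\theta'} \neq 0$, so $D \subset \supp (\theta')$. Some
apartment contains $D$ and $x'$, hence $\theta'$ has rank at least $j$.

(c) The pairs on a flat meet, so $X \subset \supp (\theta)$. Now use the definition of the rank.
\end{proof}

We say that $e$ has rank at most $d$ if this holds for all pairs that belong to $e$. By part (b)
it suffices to check pairs of level $r$. For such $e$ and $d$, and a level $t \leq r$, we define
\[
e_x^t = \sum e_\theta \; \leq \; e_x .
\]
The sum runs over the pairs $(x,\theta)$ which lie on a $d$-flat of level $t$ belonging to $e$.

\begin{prop}\label{prop:core}
The family $e^t$ satisfies \textup{(S1)} and \textup{(S2)}.
\end{prop}
\begin{proof}
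Only (S2) needs an argument. Let $(x,\theta)$ and $(y,\theta')$ lie on $d$-flats of level $t$
belonging to $e$, with Levi subgroups $M_1,M_2$ and underlying spaces $X_1,X_2$. Let $z \in [x,y]$
and let $\tau \in \Irr (G_{z,t})$ satisfy $e_\theta e_\tau e_{\theta'} \neq 0$. It suffices to show
that $(z,\tau)$ lies on a $d$-flat belonging to $e$. We may assume that $x \neq y$. By
\eqref{eq:prod}, $\theta$ and $\theta'$ meet.

\emph{Step 1. There are opposite parabolic subgroups $P_i = M_i U_i$ such that, for
$M = P_1 \cap P_2$, we have $x \in \mc B_M$ and $y \in x + \overline{\mf a_{P_2}^+}
\subset x + \mf a_M$.}

Choose a small nonempty open convex subset $D_1$ of $X_1$ which lies in one facet and has $x$ in
its closure. Choose $D_2 \subset X_2$ in the same way for $y$. Then $D_1 \subset T_\theta$ and
$D_2 \subset T_{\theta'}$. As in the proof of Lemma \ref{lem:rank}.b, $D_2 \subset \supp (\theta)$.
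Take an apartment which contains $D_1 \cup D_2$. Since $\theta$ has rank at most $d$, the sets $D_1$
and $D_2$ are open in the same $d$-dimensional affine subspace of that apartment. In particular
$d > 0$.

Let $w_i \in D_i$. Near $w_i$, the segment $[w_1,w_2]$ lies in $D_i \subset X_i$. So we can prolong
it beyond $w_i$ by a ray in $X_i$. The result is locally geodesic, hence it is a geodesic line, and
it lies in an apartment. For a dense set of $(w_1,w_2)$ both rays have regular directions, in
$\mf a_{M_1}$ and in $\mf a_{M_2}$. The stabilizers of the two ends of the line are then opposite
parabolic subgroups $P_i = M_i U_i$. The line lies in $\mc B_M$ and $w_2 \in w_1 + \mf a_{P_2}^+$.
There are only finitely many possibilities for $(P_1,P_2)$. So we can keep them fixed while
$(w_1,w_2)$ tends to $(x,y)$, and Step 1 follows.

\emph{Step 2.} We have $\theta^{U_1} \neq 0$ and $\theta'^{U_2} \neq 0$. Since $\tau$ meets both
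$\theta$ and $\theta'$, Step 1 and Lemma \ref{lem:split}.c show that $\tau^{U_1} \neq 0$ and
$\tau^{U_2} \neq 0$. So $\tau$ is $M$-split. The same argument applies to $\theta$ in place of
$\tau$. By Lemma \ref{lem:split}.c again, $(z,\tau)$ lies on the flat for $M$ through $(x,\theta)$.

Write $M = u M_1 u^{-1}$ with $u \in U_1$, and take $v \in \mf a_{P_1}^+ \subset \mf a_{M_1}$. The
rays $x + \R_{\geq 0} v$ in $\mc B_{M_1}$ and $x + \R_{\geq 0}\, uv$ in $\mc B_M$ have the same end,
so they coincide. The element $u$ fixes $x + av$ for large $a$. Hence $ux + a\, uv = x + a\, uv$, and
$ux = x$. As $u$ acts trivially on $P_1 / U_1$, the $M$-split representations $u\theta$ and $\theta$
have isomorphic $U_1$-invariants. So they are isomorphic. Therefore the flat for $M$ through
$(x,\theta)$ is the $u$-conjugate of the given flat for $M_1$. It has dimension $d$ and belongs
to $e$.
\end{proof}

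\begin{lem}\label{lem:limit}
Let $0 \leq s < r$. Let $t_n = s+$ for all $n$, or let $t_n$ be real numbers which decrease strictly
to $s$. Let $(x_n,\theta_n)$ occur in $e^{t_n}$, with $x_n \to x$. Then, for infinitely many $n$,
all constituents of $\theta_n |_{G_{x,s+}}$ occur in $e_x^{s+}$. In particular $e^{s+}$ satisfies
\textup{(S3)}.
\end{lem}
\begin{proof}
For large $n$, every apartment which contains $x_n$ also contains $x$. We conjugate by elements of
$G_x$ and pass to a subsequence. Then the flats $(\theta_{n,y})_y$ through the $(x_n,\theta_n)$ are
all for the same $M$, and lie in one apartment of $M$. Let $\sigma_n \in \Irr (G_{x_n,t_n} \cap M)$
define these flats, and let $\sigma'_n$ be a constituent of its restriction to $G_{x,s+} \cap M$.

Fix $v \in \mf a_M$ and put $w = x+v$, $w_n = x_n + v$. For large $n$ we have
$G_{w,s+} \subset G_{w_n,t_n}$ and $e_{w_n} \leq e_w$. So $e_w$ acts as $1$ on $\theta_{n,w_n}$. By
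Lemma \ref{lem:split}.b it then acts as $1$ on $i_{G_{w,s+}}(\sigma'_n)$. The case $v = 0$ leaves only
finitely many possibilities for $\sigma'_n$, so we may assume that $\sigma'_n = \sigma'$ is constant.
Then the flat over $x + \mf a_M$ defined by $\sigma'$ belongs to $e$. Its member at $x$ is a
constituent of $\theta_n$, and the other constituents are $G_x$-conjugate to it.
\end{proof}

\begin{thm}\label{thm:zero}
Let $V$ be a nonzero smooth $G$-representation. There exist $d$ and a system $e$ of rank at most
$d$ such that $e_x^{0+} V \neq 0$ for some $x \in \mc B$.
\end{thm}
\begin{proof}
Consider triples $(e,r,d)$, where $e$ is a system of level $r$ and rank at most $d$, and
$e_x^r V \neq 0$ for some $x$. They exist: take $r$ large, $d = \dim \mc B$ and $e_x = e_{G_{x,r+}}$.
This is a system by \eqref{eq:prod} and (F2), and the trivial representations along an apartment
form a $d$-flat.

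Choose a triple with $d$ minimal. Let $\mc I$ be the set of real $t \in (0,r]$ such that
$e_x^t V \neq 0$ for some $x$. For given $x$ and small $\epsilon > 0$ we have
$G_{x,t-\epsilon} = G_{x,t}$. With Lemma \ref{lem:split}.b it follows that $\mc I$ has no smallest
element. Put $s = \inf \mc I$ and $f = e^{s+}$. Since $G$ acts cocompactly on $\mc B$,
Lemma \ref{lem:limit} shows that $f_x V \neq 0$ for some $x$. It remains to exclude $s > 0$.

Assume $s > 0$. By Proposition \ref{prop:core} and Lemma \ref{lem:limit}, $f$ is a system of level
$s$. Take a pair $(x,\theta)$ of level $s$ which belongs to $f$ and occurs in $V$, and let $j$ be its
rank with respect to $f$. Let $f^{(j)}_y$ be the sum of the $e_{\theta'}$ over the pairs $(y,\theta')$
of level $s$ and rank $j$ belonging to $f$. By Lemma \ref{lem:rank}.b, idempotents of pairs of
different rank have product zero. Hence $f^{(j)}$ is again a system of level $s$, and its rank is at
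most $j$.

Choose a convex set $D \subset T_\theta$ of dimension $j$ in an apartment. We shrink it until every
affine root which takes the value $0$ or $s$ somewhere on $D$ is constant on $D$. Then $D$ lies in one
facet, and $G_{w,s}$ and $G_{w,s+}$ do not depend on $w \in D$. Fix $w \in D$, a constituent
$\theta_w$ of $\theta |_{G_{w,s}}$ and a constituent $\theta_+$ of $\theta_w |_{G_{w,s+}}$. Every
$f_{w'}$ with $w' \in D$ acts as $1$ on $\theta_+$. In particular $(w,\theta_+)$ lies on a $d$-flat
belonging to $e$, say over $X = w + \mf a_M$. An apartment of $M$ through $w$ contains $D$, and
$f_{w'} \leq e_{w'}$. So Lemma \ref{lem:rank}.c for $e$ gives $D \subset X$.

Let $L \supset M$ be the Levi subgroup whose roots are those that are constant on $D$. Then
$D \subset w + \mf a_L \subset X$. By the choice of $D$, we have $G_{w,s} \cap U = G_{w,s+} \cap U$
for every parabolic subgroup $LU$. As $\theta_+$ is $L$-split, so is $\theta_w$. Consider the flat of
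level $s$ for $L$ through $(w,\theta_w)$. By Lemma \ref{lem:split}.b its members contain those of the
flat through $(w,\theta_+)$, so they belong to $f$. By Lemma \ref{lem:rank}.b they have rank $j$.
Since $w + \mf a_L$ lies in the support of $\theta_w$, we get $\dim \mf a_L = j \leq d$.

Thus $V$ contains a member of a $j$-flat of level $s$ which belongs to $f^{(j)}$. If $j < d$, then
$(f^{(j)},s,j)$ contradicts the minimality of $d$. If $j = d$, then $s \in \mc I$, because
$f^{(j)}_y \leq e_y$ for all $y$. That is also a contradiction.
\end{proof}

\section{Finite reductive groups attached to a flat}
\label{sec:finite}

Fix a system $e$ of rank at most $d$, and write $f = e^{0+}$ and $K_x = G_{x,0+}$. We also fix a
$d$-flat $(\theta_x)_{x \in X}$ of level $0+$ which belongs to $e$, with Levi subgroup $M$. For
$x \in X$ the set $\supp (\theta_x)$ contains $X$ and is stable under the stabilizer of $\theta_x$.
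Moreover
\begin{equation}\label{eq:span}
\dim \mr{span} \big( \supp (\theta_x) \cap \mc A \big) \leq d \qquad
\text{for every apartment } \mc A \ni x .
\end{equation}

Let $E = x + \mf a_L \subset X$, with $L \supset M$. A \emph{wall} of $E$ is the zero set in $E$ of
an affine root which is not constant on $E$. Points of $E$ that lie on no wall are called
\emph{generic}. The connected components of the set of generic points are the \emph{chambers} of $E$.
Each chamber $c$ lies in one facet, so we may write $K_c$, $G_{c,0}$ and $\theta_c$.

Let $\ms G_x$ be the connected reductive $k$-group with $\ms G_x (k) = G_{x,0}/K_x$. The torus $A_M$
gives a split torus $\ms A \subset \ms G_x$. Let $v \in \mf a_M$ and let $\ms H$ be a smooth connected
subgroup normalized by $\ms A$. We denote the subgroups of $\ms H$ on which $v$ has positive weights,
respectively weight zero, by $U_{\ms H}(v)$ and $Z_{\ms H}(v)$. They are smooth and connected, and
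$U_{\ms H}(v)$ is unipotent \cite[\S 2.1]{CGP}. The group $U_{\ms G_x}(v)(k)$ is the image of
$G_{x,0} \cap U_v$. For $y = x + \epsilon v$ with $\epsilon > 0$ small,
\[
\ms G_y = Z_{\ms G_x}(v) \quad \text{and} \quad K_y = K_x (G_{x,0} \cap U_v) .
\]

Let $\Gamma_x \subset \ms G_x (k)$ be the stabilizer of $\theta_x$. An element of $G_{x,0} \cap L_v$
stabilizes $\theta_x$ if and only if it stabilizes $\theta_{L_v,x}$. Hence
$\Gamma_y = \Gamma_x \cap \ms G_y (k)$. Let $\ms H_x^+$ be the subgroup of $\ms G_x$ generated by the
tori $\gamma \ms A \gamma^{-1}$ with $\gamma \in \Gamma_x$. It is smooth, connected, defined over $k$
and normalized by $\Gamma_x$.

\begin{lem}\label{lem:alg}
For all $v \in \mf a_M$ we have $\Gamma_x \cap U_{\ms G_x}(v)(k) = U_{\ms H_x^+}(v)(k)$.
\end{lem}
\begin{proof}
We may assume that $v$ comes from a cocharacter $\lambda$ of $\ms A$. If $u$ lies in the left hand
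side, then $u \lambda (a) u^{-1} \lambda (a)^{-1} \in \ms H_x^+$ for all $a$. Letting $a \to 0$ we find
$u \in \ms H_x^+$.

For the converse, let $n \neq p$ be a prime. Let $F_n / F$ be the unramified extension of degree $n$,
with residue field $k_n$. Its Galois group $C$ acts on the pro-$p$ group
$K_{x,n} = \mc G (F_n)_{x,0+}$, with fixed points $K_x$. The Glauberman correspondence \cite{Gla} is a
bijection from $\Irr (K_{x,n})^C$ to $\Irr (K_x)$. It is characterized by the property that the
restriction of a representation is congruent modulo $n$ to $\pm$ its image. In particular it is
$G_x$-equivariant. Let $\theta_{x,n}$ correspond to $\theta_x$, and let
$\Gamma_{x,n} \subset \ms G_x (k_n)$ be its stabilizer. Then
$\Gamma_{x,n} \cap \ms G_x (k) = \Gamma_x$.

For $P = MU$, let $N$ be the intersection of $K_{x,n}$ with the group of $F_n$-points of the unipotent
radical. We sum the character of $\theta_{x,n}$ over a finite $C$-stable quotient of $N$ and discard the
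free $C$-orbits. This gives
\[
\dim \theta_{x,n}^N \equiv \dim \theta_{x,n}^{K_x \cap U} \equiv \pm \dim \theta_x^U \pmod n .
\]
The last dimension is a power of $p$. So $\theta_{x,n}$ is split with respect to the group of
$F_n$-points of $M$. By Lemma \ref{lem:split}.a it is stabilized by the compact central elements of that
group. Therefore $\Gamma_{x,n}$ contains $\gamma \ms A (k_n) \gamma^{-1}$ for all $\gamma \in \Gamma_x$.

For suitable $\gamma_1,\ldots,\gamma_m \in \Gamma_x$, the multiplication map
$\prod_i \gamma_i \ms A \gamma_i^{-1} \to \ms H_x^+$ is surjective. By the Lang--Weil estimates, for large
$n$ the image of its $k_n$-points has at least $c\, q^{n \dim \ms H_x^+}$ elements, with $c > 0$
independent of $n$. So the index of $\Gamma_{x,n} \cap \ms H_x^+ (k_n)$ in $\ms H_x^+ (k_n)$ is bounded.
Writing $\ms V = U_{\ms H_x^+}(v)$, the same bound holds for the index of
$\Gamma_{x,n} \cap \ms V (k_n)$ in $\ms V (k_n)$.

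The group $U_{\ms G_x}(v)(k_n)$ has a filtration whose quotients are $k_n$-vector spaces on which
$\lambda (a)$ acts as $a^i$, for finitely many $i > 0$. For large $n$ the $i$-th powers generate $k_n$
additively. Then the order of every subgroup normalized by $\lambda (k_n^\times)$ is a power of $q^n$.
So the above index is a power of $q^n$, and it equals $1$ for large $n$. Hence
$\ms V (k) \subset \Gamma_x$.
\end{proof}

Let $\ms H_x$ be the subgroup generated by the $U_{\ms H_x^+}(v)$ with $v \in \mf a_M$.

\begin{prop}\label{prop:red}
\enuma{
\item The $k$-group $\ms H_x$ is semisimple.
\item $\ms A$ is a maximal split torus of $\ms A \ms H_x$.
\item For $y = x + \epsilon v$, the group $\ms H_y$ is the derived group of $Z_{\ms H_x}(v)$.
}
\end{prop}
\begin{proof}
(a) Let $\ms R$ be the unipotent radical of $\ms H_x^+$. We first show that $\ms A$ centralizes $\ms R$.
Suppose that $\ms A$ has a nonzero weight $\alpha$ on $\mr{Lie}(\ms R)$. Take $v$ in general position in
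$\ker \alpha \subset \mf a_M$, and a regular $\lambda \in \mf a_P^+$ with $\alpha (\lambda) > 0$. The point
$y = x + \epsilon v$ lies on exactly one wall of $X$. The group $U_{Z_{\ms R}(v)}(\lambda)$ is nontrivial,
connected and unipotent, so it has a nontrivial $k$-point. Lift that point to
$u \in G_{y,0} \cap L_v \cap U$. By Lemma \ref{lem:alg}, $u$ stabilizes $\theta_y$.

Let $c$ be the chamber of $X$ adjacent to $y$ on the side of $-\lambda$. Let $\mc A \supset X$ be an
apartment of $M$. We have $G_{c,0} = K_c (G_{c,0} \cap M)$. By the Bruhat decomposition
\[
u = k_1 m k_2 , \qquad m = l_1 n l_2 ,
\]
with $k_i \in K_c$, $l_i \in G_{c,0} \cap M$ and $n \mc A = \mc A$. The apartment $k_1 l_1 \mc A$ contains
$c$ and $uc$, and both lie in $\supp (\theta_y)$. So \eqref{eq:span} gives $nc \subset X$. Thus $m$
stabilizes $X$ and normalizes $M$. It lies in $G_{y,0}$, so it fixes the wall through $y$. It does not fix
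$c$, because by (F1) $u$ does not. Hence $m$ acts on $X$ as the reflection in that wall. It lies in $L_v$
and exchanges $U \cap L_v$ with $\bar U \cap L_v$.

Modulo $K_y \cap L_v$ we now have $u = \bar u_1 m \bar u_2$, with
$\bar u_i \in G_{y,0} \cap L_v \cap \bar U$. For $\theta = \theta_{L_v,y}$ this gives
$\bar u_1^{-1} \theta \cong m \bar u_2 \theta$. The left hand side has the same invariants under
$\bar U \cap L_v$ as $\theta$, as a representation of $K_y \cap M$. The right hand side has nonzero
invariants under $U \cap L_v$. By Lemma \ref{lem:split}.a, $\bar u_1^{-1} \theta \cong \theta$. In the same
way $\bar u_2 \theta \cong \theta$. By Lemma \ref{lem:alg} the images of the $\bar u_i$ lie in
$U_{\ms H_x^+}(-\lambda)$. So the image of $m$ lies in the connected solvable group
$\ms A \, U_{\ms H_x^+}(-\lambda) \, \ms R$. It normalizes $\ms A$ without centralizing it, which is
impossible in such a group.

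So $\ms A$ centralizes $\ms R$. Then so do its $\Gamma_x$-conjugates, and $\ms R$ is central in
$\ms H_x^+$. It follows that the whole radical of $\ms H_x^+$ is central. Thus the $\bar k$-points of the
derived group of $\ms H_x^+$ form a perfect central extension of the $\bar k$-points of a semisimple
group. Over $\bar k$, a simply connected semisimple group is its own universal central extension
\cite[\S\S 6--7]{Ste}. Hence the derived group of $\ms H_x^+$ has finite centre, and it is semisimple. The
group $\ms H_x$ is the product of those of its simple factors which are not centralized by $\ms A$.

(b) Let $\ms A' \supset \ms A$ be a maximal split torus of $\ms A \ms H_x$. Let $\beta$ be a root of
$(\ms A \ms H_x,\ms A')$ which is nontrivial on $\ms A$. By Lemma \ref{lem:alg}, the reflection $s_\beta$ is
represented by some $\gamma \in \Gamma_x$. Near $x$, the apartments through $x$ correspond to the maximal
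split tori of $\ms G_x$, and $X$ corresponds to the subtorus $\ms A$ \cite[\S 3.5]{Tit}. Since $\ms A$ and
$\gamma \ms A \gamma^{-1}$ both lie in $\ms A'$, the germs of $X$ and $\gamma X$ at $x$ lie in one
apartment. By \eqref{eq:span} they coincide. So $s_\beta$ normalizes $\ms A$, and
$\beta^\vee \in X_* (\ms A) \otimes \Q$.

Consequently every root which is not orthogonal to $\beta$ is also nontrivial on $\ms A$. Each irreducible
component of the root system contains a root that is nontrivial on $\ms A$. So all roots have this
property, all coroots lie in $X_* (\ms A) \otimes \Q$, and $\ms A' = \ms A$.

(c) We have $\ms H_y^+ \subset Z_{\ms H_x^+}(v)$. For $\lambda \in \mf a_M$, the connected unipotent groups
$U_{\ms H_y^+}(\lambda) \subset U_{Z_{\ms H_x^+}(v)}(\lambda)$ have the same $k$-points, by
Lemma \ref{lem:alg}. So they are equal. By (b) the groups on the right generate the derived group of
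$Z_{\ms H_x}(v)$.
\end{proof}

Let $\tH_x$ be the simply connected cover of $\ms H_x$. We want $\tH_x (k)$ to act on
\[
V (\theta_x) = \Hom_{K_x}(\theta_x,V) ,
\]
for every smooth $G$-representation $V$. Consider the couples $(g,I)$ with $g \in G_{x,0}$ and
$I \in GL (\theta_x)$ such that $I \theta_x (h) I^{-1} = \theta_x (g h g^{-1})$ for all $h \in K_x$. Let
$\hat \Gamma_x$ be the group of such couples, modulo the $(h,\theta_x (h))$ with $h \in K_x$. It is a central
extension of $\Gamma_x$ by $\C^\times$, and it acts on $V (\theta_x)$ by $\phi \mapsto g \phi I^{-1}$.

Suppose that $u \in G_{x,0} \cap U$ stabilizes $\theta_x$, where $P = MU$. Any $I$ for $u$ preserves
$\theta_x^U$ and commutes there with $K_x \cap M$. So there is a unique $I_u$ which is the identity on
$\theta_x^U$. If $u$ also lies in $U'$, then $I_u$ commutes with $e_{K_x \cap U'}$. By
Lemma \ref{lem:split}.a it is then the identity on $\theta_x^{U'}$. So $I_u$ does not depend on $P$. We call
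$(u,I_u)$ the \emph{normalized lift} of $u$.

\begin{prop}\label{prop:action}
\enuma{
\item There is a unique homomorphism $s_x : \tH_x (k) \to \hat \Gamma_x$ which is given by the normalized
lifts on all the groups $U_{\ms H_x}(v)(k)$.
\item Let $y = x + \epsilon v$. Then $e_{\theta_y}$ acts on
$e_{\theta_x} V = \theta_x \otimes V (\theta_x)$ as $1 \otimes e_{U_{\ms H_x}(v)(k)}$.
}
\end{prop}
\begin{proof}
(a) For regular $\lambda$ put $\ms V_\lambda = U_{\ms H_x}(\lambda)(k)$. By Proposition \ref{prop:red}.b
these are Sylow $p$-subgroups of $\tH_x (k)$, and they generate $\tH_x (k)$. This proves uniqueness. With
Lemma \ref{lem:alg} it also shows that $\tH_x (k)$ maps to $\Gamma_x$.

Taking determinants, we see that the class of the extension $\hat \Gamma_x$ is killed by a power of $p$. The
normalized lifts split it over $\ms V_\lambda$. So it splits over $\tH_x (k)$. On $\ms V_\lambda$, any
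splitting differs from the normalized lifts by a character $\chi_\lambda$. The $\chi_\lambda$ agree on
intersections and are permuted by the normalizer of $\ms A$ in $\tH_x (k)$. By the Bruhat decomposition,
$\chi_\lambda$ takes equal values on elements of $\ms V_\lambda$ that are conjugate in $\tH_x (k)$. Hence it
extends to a character of $\tH_x (k)$, by the stable elements theorem \cite[XII.10.1]{CaEi}. Twisting the
splitting by the inverse of that character gives $s_x$.

(b) The group $K_x$ is normal in $K_y$, and $\theta_x$ occurs in $\theta_y$ by Lemma \ref{lem:split}.b. We
have $K_x \cap \bar U_v = K_y \cap \bar U_v$, and the invariants of both representations under this group are
irreducible for $K_x \cap L_v$. So $\theta_x$ occurs only once. By Clifford theory $\theta_y$ is induced from
an extension $\tilde \theta$ of $\theta_x$ to its stabilizer in $K_y$, and
$e_{\theta_y} e_{\theta_x} = e_{\tilde \theta}$. By Lemma \ref{lem:alg} this stabilizer is the preimage of
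$U_{\ms H_x}(v)(k)$.

The group $K_y \cap U_v$ permutes the $K_x$-isotypic components of $\theta_y$ transitively. So the projection
$\theta_y^{U_v} \to \theta_x^{U_v}$ is nonzero, and hence surjective. It follows that $\tilde \theta (u)$ is
the identity on $\theta_x^{U_v}$ for $u \in U_v$ in the stabilizer. Thus $\tilde \theta (u) = I_u$, which
proves the claim.
\end{proof}

We will need that these constructions are compatible with Levi subgroups. For $L \supset M$, define
$\hat \Gamma_{L,x}$ like $\hat \Gamma_x$, using $G_{x,0} \cap L$ and $\theta_{L,x}$. It depends only on
$E = x + \mf a_L$, so we call it $\hat \Gamma_E$. Let $LU$ be a parabolic subgroup. Restricting $I$ to
$\theta_x^U = \theta_{L,x}$ identifies the part of $\hat \Gamma_x$ that lies over $L$ with $\hat \Gamma_E$.
By Lemma \ref{lem:split}.a this does not depend on $U$. It is transitive in $L$ and it preserves normalized
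lifts. For generic $x \in E$ it is an isomorphism $\hat \Gamma_x \cong \hat \Gamma_E$. With
Propositions \ref{prop:red}.c and \ref{prop:action}.a we conclude:
\begin{enumerate}[(C1)]
\item The generic points of $E$ all give the same group $\tH_E$ and the same homomorphism
$s_E : \tH_E (k) \to \hat \Gamma_E$.
\item Let $E' = x + \mf a_{L'} \subset E$. Then $\tH_E$ is the derived group of the centralizer of $\mf a_L$ in
$\tH_{E'}$. The homomorphism $s_{E'}$ maps the $k$-points of this centralizer to $\hat \Gamma_E$, and it
extends $s_E$.
\end{enumerate}

\section{Types and their Hecke algebras}
\label{sec:Hecke}

Let $V_0$ be an irreducible representation in $\Rep (G)_{\mf s}$. Take $e$ and $d$ from
Theorem \ref{thm:zero} and put $f = e^{0+}$. Among the points $x_0$ with $f_{x_0} V_0 \neq 0$, choose one whose
facet has maximal dimension. Choose a $d$-flat $(\theta_x)_{x \in X}$ belonging to $e$, with $x_0 \in X$, such
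that $\theta_{x_0}$ occurs in $V_0$. Let $M$ be its Levi subgroup and let $\mc A \supset X$ be an apartment of
$M$.

The intersection of $X$ with the facet of $x_0$ spans a subspace $E = x_0 + \mf a_L$, where $L \supset M$. The
point $x_0$ lies in a chamber $c_0$ of $E$. Let $L_E$ be the stabilizer of $E$ in $L$. It is compact modulo the
centre of $L$. Its unique maximal compact subgroup $J_L$ is the pointwise stabilizer of $E$ in $L \cap G^1$. For
$y \in E$ the group $J_y = K_y J_L$ is $L$-decomposed. For a chamber $c$ we have $G_{c,0} \subset J_c$.

Take an irreducible $J_{c_0}$-subrepresentation of $V_0$ which contains $\theta_{c_0}$. It is $L$-split, so it
corresponds to some $\rho_L \in \Irr (J_L)$. We put
\[
\rho_y = i_{J_y}(\rho_L) \quad \text{and} \quad V (\rho_y) = \Hom_{J_y}(\rho_y,V) \qquad (y \in E) .
\]
By Lemma \ref{lem:split}.b, $\rho_y |_{K_y}$ is a sum of $J_L$-conjugates of $\theta_y$. In particular
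$e_{\rho_y} \leq f_y$. The type in Theorem \ref{thm:A} will be $(J,\rho) = (J_{c_0},\rho_{c_0})$.

We view $\mc H (G,J,\rho)$ as the endomorphism algebra of the functor $V \mapsto V (\rho)$. More generally,
natural transformations $V (\rho_c) \to V (\rho_{c'})$ are given by compactly supported operator-valued
functions on $G$, and they compose by convolution. Those supported on $J_{c'} g J_c$ correspond to the
intertwiners between $g \rho_c$ and $\rho_{c'}$. We write $a \sim b$ if $a \in \C^\times b$.

By Lemma \ref{lem:split}.b--c, the space $\Hom_{J_c \cap J_{c'}}(\rho_c,\rho_{c'})$ is a line $\C \phi$. So
$e_{\rho_{c'}} : \rho_c \otimes V (\rho_c) \to \rho_{c'} \otimes V (\rho_{c'})$ has the form
$\phi \otimes \Theta_{c',c}$. Here $\Theta_{c',c}$ spans the natural transformations supported on $J_{c'} J_c$.

Let $c$ and $c'$ be adjacent, and let $x$ be a point of their common face which lies on only one wall. Choose a
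regular $\lambda \in \mf a_L$ with $x - \epsilon \lambda \in c$ and $x + \epsilon \lambda \in c'$. Put
$U = U_\lambda$ and $\ms V^\pm = U_{\ms H_x}(\pm \lambda)(k)$. Then $J_c \cap J_{c'} = J_x$, and $\rho_x$ is the
common constituent of $\rho_c$ and $\rho_{c'}$. Also $J_c \cap U = J_x \cap U$.

An irreducible $J_c$-representation which contains $\theta_c$ is $L$-split. If it contains $\rho_x$ as well, then
its $U$-invariants are $\rho_L$, so it is $\rho_c$. Similarly, $\theta_c$ is the only constituent of
$\rho_c |_{K_c}$ that contains $\theta_x$. Hence $e_{\rho_c}$ and $e_{\theta_c}$ agree on the image of the
idempotent $e_{\rho_x} e_{\theta_x}$, with which both commute. The same holds for $c'$. By
Proposition \ref{prop:action}.b,
\begin{equation}\label{eq:finite}
e_{\rho_c} = 1 \otimes e_{\ms V^-} \quad \text{and} \quad e_{\rho_{c'}} = 1 \otimes e_{\ms V^+}
\quad \text{on } e_{\rho_x} e_{\theta_x} V \subset \theta_x \otimes V (\theta_x) .
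\end{equation}

\begin{lem}\label{lem:theta}
\enuma{
\item Every $\Theta_{c',c}$ is invertible. If no wall separates $c'$ from both $c$ and $c''$, then
$\Theta_{c'',c'} \Theta_{c',c} \sim \Theta_{c'',c}$.
\item If $z \in \mc A$ and $f_z e_{\rho_c} \neq 0$, then $z \in E$.
}
\end{lem}
\begin{proof}
(a) By a theorem of Howlett and Lehrer \cite[Theorem 2.4]{HoLe}, in any representation of $\tH_x (k)$ the
idempotent $e_{\ms V^+}$ maps the $\ms V^-$-invariants bijectively to the $\ms V^+$-invariants. With
\eqref{eq:finite}, this shows that $\Theta_{c',c}$ is invertible for adjacent chambers.

Suppose that no wall separates $c'$ from both $c$ and $c''$. Choose $Q = LU$ such that $c''$ meets
$c + \mf a_Q^+$. By (F1), $J_{c'} \cap U \subset J_{c''}$ and $J_{c'} \cap \bar U \subset J_c$. So
$\Theta_{c'',c'} \Theta_{c',c}$ is supported on $J_{c''} J_c$, and it is a multiple of $\Theta_{c'',c}$. Both
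claims follow by induction along minimal galleries.

(b) By (a), $V_0$ contains $\rho_c$. The facets which contain the chambers of $E$ all have the same dimension.
Fix $y \in c$. By (S2) for $f$, the set of $z$ with $f_z e_{\rho_c} \neq 0$ is star-shaped with centre $y$. So we
may assume that $z$ is close to $y$. Then $f_z \in \mc H (J_c)$, and therefore $f_z V_0 \neq 0$. By the choice of
$x_0$, the point $z$ lies in the facet of $y$. For some $l \in J_L$ we have $lz \in \supp (\theta_y)$. The point
$lz$ lies in the same facet, so $lz \in X$ by Lemma \ref{lem:rank}.c. Hence $lz \in E$ and $z = lz$.
\end{proof}

\begin{prop}\label{prop:type}
The pair $(J,\rho)$ is an $\mf s$-type, and Theorem \ref{thm:A}.b holds.
\end{prop}
\begin{proof}
Suppose that $l \in L$ intertwines $\rho_L$. By Lemma \ref{lem:split}.b it intertwines $\rho$, so
$f_z e_\rho \neq 0$ for all $z \in l c_0$. Multiplying $l$ on the left by an element of $J_L$, we can achieve that
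$lE \subset \mc A$. Then Lemma \ref{lem:theta}.b gives $l \in L_E$. By Mackey's criterion,
$\pi_L = \ind_{L_E}^L \tilde \rho_L$ is irreducible and supercuspidal for any $\tilde \rho_L \in \Irr (L_E)$ that
contains $\rho_L$, and $\pi_L^1 = \ind_{J_L}^{L^1} \rho_L$ is irreducible. By \cite[(5.4)]{BuKu1}, $(J_L,\rho_L)$ is
an $[L,\pi_L]_L$-type.

Fix any $Q = LU$ and put $\varepsilon_c = e_{\rho_c} e_{J_c \cap U}$. By Lemma \ref{lem:split}.a,
\begin{equation}\label{eq:eps}
\rho_L \otimes V (\rho_c) \cong \varepsilon_c V = e_{J_c \cap U} \, e_{\rho_L} \, e_{J_c \cap \bar U} V .
\end{equation}
Take a ray in $E$ that starts in $c_0$, has direction in $\mf a_Q^+$ and crosses one wall at a time. Let
$c_0,c_1,\ldots$ be the chambers along it. Consider two consecutive ones $c,c'$ and the crossing point $x$. Then
$\rho_c^U = \rho_x^U$, so $\varepsilon_c V$ is $\rho_x$-isotypic. Every irreducible $J_{c'}$-representation that
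contains $\rho_x$ has $\rho_L$ in its $\bar U$-invariants. So only $\rho_{c'}$ among them has nonzero
$U$-invariants. Hence $e_{J_{c'} \cap U}$ agrees with $\varepsilon_{c'}$ on $\varepsilon_c V$. This map is the
tensor product of $\Theta_{c',c}$ and the projection $\rho_x^U \to \rho_{c'}^U$. The projection is nonzero, because
the $(J_{c'} \cap U)$-translates of $\rho_x$ span $\rho_{c'}$. So
$e_{J_{c'} \cap U} : \varepsilon_c V \to \varepsilon_{c'} V$ is bijective.

The groups $J_{c_n} \cap U$ exhaust $U$. It follows that $\varepsilon_{c_0} V$ injects into the Jacquet module
$V_U$, and that all $\varepsilon_{c_n} V$ have the same image there. Every vector of $V$ is fixed by
$J_{c_n} \cap \bar U$ for large $n$. So by \eqref{eq:eps} this image is $e_{\rho_L} V_U$. We obtain a natural
isomorphism
\begin{equation}\label{eq:Jacquet}
\Hom_J (\rho,V) \cong \Hom_{J_L}(\rho_L,V_U) ,
\end{equation}
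for every $Q$ with Levi factor $L$. Therefore an irreducible $V$ contains $\rho$ if and only if its inertial
support is $[L,\pi_L]_G$. As $V_0$ contains $\rho$, this class is $\mf s$. Finally \eqref{eq:Jacquet} and
Bernstein's second adjointness give $\ind_J^G \rho \cong I_{\bar Q}^G (\ind_{J_L}^L \rho_L)$.
\end{proof}

Let $N (\rho)$ be the group of $n \in N_G (L)$ with $nE = E$ and $n \rho_L \cong \rho_L$. The group
$W = N (\rho) / J_L$ acts on $E$ by isometries and permutes the walls. It contains a lattice of translations,
coming from $A_L$. Its normal subgroup $W^1 = (N (\rho) \cap G^1) / J_L$ acts faithfully.

Every $w \in W$ gives isomorphisms $\iota_w : V (\rho_c) \to V (\rho_{wc})$, defined up to scalars. They satisfy
$\iota_w \iota_{w'} \sim \iota_{ww'}$ and $\iota_w \Theta_{c',c} \sim \Theta_{wc',wc}\, \iota_w$.

\begin{lem}\label{lem:basis}
For every chamber $c$, the elements $\Theta_{c,wc}\, \iota_w$ with $w \in W$ form a basis of
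$\mc H (G,J_c,\rho_c)$.
\end{lem}
\begin{proof}
By the Bruhat decomposition, every $J_c$-double coset contains an $n$ with $n \mc A = \mc A$. If $n$ intertwines
$\rho_c$, then $nc \subset E$ by Lemma \ref{lem:theta}.b. So $n$ stabilizes $E$ and normalizes $L$, and
$n \rho_c = i_{J_{nc}}(n \rho_L)$. By Lemma \ref{lem:split}.c, $n \in N (\rho)$ and the intertwining space has
dimension one. For a suitable $Q = LU$ we have $J_c J_{nc} \subset \bar U J_L U$, and this set meets $N_G (L)$ in
$J_L$. So different elements of $W$ give different double cosets.
\end{proof}

Let $c$ and $c'$ be adjacent along a wall $H$, and put $Z = \Theta_{c,c'} \Theta_{c',c}$. This element is
supported on the compact group $J^H$ of elements of $G^1$ that fix the common face of $c$ and $c'$ pointwise.
Apart from $1$, the only element of $W$ that can be represented in $J^H$ is a reflection $s_H \in W^1$ in $H$. If
there is no such element, then $Z$ is a scalar.

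Otherwise $T = \Theta_{c,c'}\, \iota_{s_H}$ satisfies $T^2 \sim Z$, and $1$ and $T$ span the semisimple algebra of
intertwiners of $\ind_{J_c}^{J^H} \rho_c$. The trace of $T$ on that representation is zero. So we can scale $T$ to
have eigenvalues $q_H \geq 1$ and $-1$. In the first case we put $q_H = 1$. In both cases
\begin{equation}\label{eq:Z}
Z \text{ is semisimple and has at most two eigenvalues, with ratio } q_H^2 .
\end{equation}
Let $b,b'$ be two other chambers adjacent along $H$, with $b$ on the side of $c$. By Lemma \ref{lem:theta}.a,
\[
\Theta_{b,b'} \Theta_{b',b} \Theta_{b,c} \sim \Theta_{b,b'} \Theta_{b',c'} \Theta_{c',c} \sim
\Theta_{b,c} \Theta_{c,c'} \Theta_{c',c} .
\]
So $q_H$ depends only on $H$. We call $H$ \emph{relevant} if $q_H > 1$.

The set of relevant walls is locally finite and stable under $W$. Hence the reflections $s_H$ in relevant walls
generate a normal subgroup $W_\af$ of $W$, which is a product of irreducible affine Weyl groups. Let $C$ be the
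alcove for $W_\af$ which contains $c_0$, let $S_\af$ be the set of reflections in its walls and let $\Omega$ be
its stabilizer in $W$. Then $W = W_\af \rtimes \Omega$. Let $\mc H (W_\af,\mathbf q)$ be the Iwahori--Hecke
algebra of $(W_\af,S_\af)$ with the parameters $q_H$.

\begin{thm}\label{thm:Hecke}
There is an isomorphism
\[
\mc H (G,J,\rho) \cong \mc H (W_\af,\mathbf q) \rtimes \C [\Omega,\natural] ,
\]
for some $2$-cocycle $\natural$. It respects traces and involutions.
\end{thm}
\begin{proof}
We claim that $\Theta_{c'',c'} \Theta_{c',c} \sim \Theta_{c'',c}$ as soon as no \emph{relevant} wall separates
$c'$ from both $c$ and $c''$. Along a minimal gallery we reduce to the case that $c'$ and $c''$ are adjacent. If
their common wall does not separate $c'$ from $c$, then Lemma \ref{lem:theta}.a applies. Otherwise that wall is
not relevant and $\Theta_{c',c} \sim \Theta_{c',c''} \Theta_{c'',c}$. Then the claim follows from \eqref{eq:Z}.

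Put $T_w = \Theta_{c_0,w c_0}\, \iota_w$, and let $\ell (w)$ be the number of relevant walls between $C$ and $wC$.
By the claim,
\[
T_w T_{w'} \sim T_{ww'} \qquad \text{if } \ell (ww') = \ell (w) + \ell (w') .
\]
Let $s = s_H \in S_\af$ and let $c \subset C$ be a chamber adjacent to $H$. By the claim, $\Theta_{c,c_0}$
conjugates $T_s$ to a multiple of $\Theta_{c,sc}\, \iota_s$. So we can scale $T_s$ to have eigenvalues $q_H > 1$
and $-1$. With this normalization, if $T_s$ is conjugate to $\gamma T_{s'}$ with $\gamma \in \C^\times$, then
$\gamma = 1$. To see this, compare the eigenvalues of smallest modulus.

It follows that $T_\omega T_s T_\omega^{-1} = T_{\omega s \omega^{-1}}$ for $\omega \in \Omega$. Let
$s,t \in S_\af$ be such that $st$ has finite order $m$. Let $b_s = T_s T_t \cdots$ and $b_t = T_t T_s \cdots$,
with $m$ factors each. Then $b_s = \gamma b_t$ for some $\gamma$. For a suitable $s' \in \{s,t\}$ we have
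$T_s b_t = b_s T_{s'} = \gamma b_t T_{s'}$. So $\gamma = 1$ and the braid relations hold. With
Lemma \ref{lem:basis} this gives the isomorphism.

By considering supports we see that the trace vanishes on $T_w$ for $w \neq 1$, and that
$T_w^* \sim T_{w^{-1}}$. Hence $T_s$ is self-adjoint, and the $T_\omega$ can be scaled to be unitary.
\end{proof}

\section{Matching with unipotent Hecke algebras}
\label{sec:match}

We first recall what we need about finite reductive groups. Let $\ms H$ be a connected reductive $k$-group, let
$\ms L$ be a Levi factor of a parabolic $k$-subgroup, and let $\tau \in \Irr (\ms L (k))$ be cuspidal.

Suppose that $\ms L$ is maximal or equal to $\ms H$. Then the Harish-Chandra induction $R \tau$ has length at most
two. If it is reducible, let $q (\ms H,\ms L,\tau) \geq 1$ be the ratio of the dimensions of its constituents.
Otherwise put $q (\ms H,\ms L,\tau) = 1$. Let $\ms V^-$ be the group of $k$-points of the unipotent radical used
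to form $R \tau$, and let $\ms V^+$ be its opposite. The argument for \eqref{eq:Z} shows:
\begin{equation}\label{eq:Zfinite}
\parbox{0.82\textwidth}{any nonzero vector of $\tau \subset R \tau$ involves at most two eigenvalues of
$e_{\ms V^-} e_{\ms V^+} e_{\ms V^-}$, and their ratio is $q (\ms H,\ms L,\tau)^2$.}
\end{equation}
In particular $q (\ms H,\ms L,\tau)$ does not change when we pass to a regular embedding of $\ms H$ and to a
representation lying over $\tau$.

Let $\ms T \subset \ms L$ be a maximal $k$-torus and let $\vartheta$ be a character of $\ms T (k)$. We say that
$(\ms T,\vartheta)$ is \emph{attached} to $\tau$ if $\tau$ lies in the rational Lusztig series of
$(\ms T,\vartheta)$. Let $\Psi_{\ms H}$ be the set of absolute roots $\alpha$ of $(\ms H,\ms T)$ for which
$\vartheta \circ N \circ \alpha^\vee$ is trivial. Here $N$ is the norm map from a splitting field of $\ms T$. This
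is a root system with an action of Frobenius, and it contains $\Psi_{\ms L}$. We use the following results.
\begin{enumerate}[(J1)]
\item Let $\phi : \ms L' \to \ms L$ be a homomorphism of connected reductive $k$-groups which restricts to an
isomorphism of their derived groups, and suppose that these are simply connected. If $\tau'$ is a constituent of
$\phi^* \tau$, then the pairs attached to $\tau'$ are exactly the pullbacks of the pairs attached to $\tau$.
\item A semisimple $k$-group with root system $\Psi_{\ms L}$ has a cuspidal unipotent representation. The space of
Frobenius-fixed vectors of $X_* (\ms T) \otimes \R$ killed by $\Psi_{\ms L}$ is the cocharacter space $\mf z$ of the
split centre of $\ms L$.
\item Let $\ms L$ be maximal. If $\Psi_{\ms H} = \Psi_{\ms L}$, then $q (\ms H,\ms L,\tau) = 1$. Otherwise
$q (\ms H,\ms L,\tau)$ equals the analogous number for a cuspidal unipotent representation and groups with root
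systems $\Psi_{\ms H} \supset \Psi_{\ms L}$. That number is a positive integral power of $q$. It depends only on the
two Coxeter diagrams with their Frobenius action.
\item The kernels in $\mf z$ of the roots in $\Psi_{\ms H} \setminus \Psi_{\ms L}$ are the mirrors of a finite
reflection group. This group is the relative Weyl group of the cuspidal unipotent representation in (J2).
\end{enumerate}
For groups with connected centre, (J2) and (J3) express that Lusztig's Jordan decomposition respects cuspidality
and Hecke algebra parameters; see \cite[Theorem 8.6]{LusChar} and \cite[Theorem 3.2.22]{GeMa}. The general case
follows by a regular embedding. The unipotent parameters and (J4) are in \cite[\S 5]{LusCox} and
\cite[\S 3 and Table II]{LusChe}.

For (J1), factor $\phi$ through $\ms L \times (\ms L' / \ms L'_{\mr{der}})$. By
\cite[Proposition 11.7]{Bon}, the dual homomorphism sends the semisimple class of $\tau$ to that of $\tau'$. Both
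dual groups have connected centre, so their $k$-points surject onto those of their common adjoint group. This
gives the correspondence of pairs.

We return to the situation of Section \ref{sec:Hecke}. Put
\[
\ms D = \tH_E \quad \text{and} \quad \tau = \Hom_{K_{x_0} \cap L}(\theta_{L,x_0},\rho_L) .
\]
The group $\hat \Gamma_E$ acts on $\tau$. For $x \in E$, restriction to invariants under a unipotent radical
identifies $\Hom_{K_x}(\theta_x,\rho_x)$ with $\tau$, equivariantly for $\hat \Gamma_E$. For a nonempty
intersection $E'$ of walls of $E$, let $\ms L_{E'}$ be the centralizer of $\mf a_L$ in $\tH_{E'}$. By (C2) its
derived group is $\ms D$. Also by (C2), the groups $\ms L_{E'}(k)$ act on $\tau$, compatibly with the inclusions
between them.

\begin{lem}\label{lem:param}
\enuma{
\item The representation $\tau$ of $\ms D (k)$ is cuspidal. The dimension of the split centre of $\ms L_{E'}$ is at
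most $\dim E - \dim E'$.
\item Let $H$ be a wall of $E$ and let $\tau_H$ be an irreducible $\ms L_H (k)$-constituent of $\tau$. Then
$q_H = q (\tH_H,\ms L_H,\tau_H)$.
}
\end{lem}
\begin{proof}
(a) Let $v \in \mf a_M \setminus \mf a_L$. By the choice of $x_0$, the representation $\theta_{x_0 + \epsilon v}$
does not occur in $V_0$. By Proposition \ref{prop:action}.b, $\tau \subset V_0 (\theta_{x_0})$ has no nonzero vector
fixed by $U_{\ms D}(v)(k)$. With Proposition \ref{prop:red}.b this shows that $\tau$ is cuspidal.

It also shows that $U_{\ms D}(v) \neq 1$. So the common kernel in $\mf a_M$ of the roots of $\ms D$ is $\mf a_L$. By
Proposition \ref{prop:red}.b the cocharacter space of the split centre of $\ms L_{E'}$ therefore embeds in $\mf a_L$.
It meets the direction of $E'$ trivially, because that direction is killed by all roots of $\tH_{E'}$.

(b) Take $c,c',x$ as in \eqref{eq:finite}, with $x \in H$, and take $V = \ind_{J_c}^G \rho_c$. The subspace
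$\rho_x \subset \rho_c \subset V$ gives a copy of $\tau$ in $V (\theta_x)$, which is fixed by $\ms V^-$. The
stabilizer of $c$ in $\tH_x (k)$ is $\ms L_H (k) \ms V^-$. So the translates of this copy of $\tau$ by
representatives for the cosets of $\ms L_H (k) \ms V^-$ have disjoint supports in $G$. Hence $\tau_H$ generates a copy
of $R \tau_H$.

On $\rho_x \otimes V (\rho_c)$, the operator $e_{\rho_c} e_{\rho_{c'}} e_{\rho_c}$ is a nonzero multiple of
$1 \otimes Z$. The vector of $V (\rho_c)$ given by $\rho_c \subset V$ generates a free module over the Hecke algebra.
So every nonzero vector of $\rho_x \subset V$ involves all eigenvalues of $Z$. Now compare \eqref{eq:finite},
\eqref{eq:Z} and \eqref{eq:Zfinite}.
\end{proof}

Let $\mc G'$ be an $F$-simple simply connected group which splits over $F_\nr$. Its local index is the affine Dynkin
diagram $\Delta'$ of $\mc G' (F_\nr)$, with the action of Frobenius. Let $\sigma'$ be a cuspidal unipotent
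representation of a non-maximal parahoric subgroup $P_{\mf f}$, which corresponds to a subset
$\Delta'_{\mf f} \subset \Delta'$. By \cite{Mor} and \cite[\S 1]{LusUni}, see also \cite[\S 3]{SolRam}, the algebra
$\mc H (G',P_{\mf f},\sigma')$ is the Iwahori--Hecke algebra of an affine Weyl group. Its generators are indexed by the
Frobenius orbits $O$ in $\Delta' \setminus \Delta'_{\mf f}$. The parameter of $O$ is the number in (J3) for
$\Delta'_{\mf f} \subset \Delta'_{\mf f} \cup O$. The generators for $O$ and $O'$ generate the group in (J4) for
$\Delta'_{\mf f} \subset \Delta'_{\mf f} \cup O \cup O'$, unless that union is $\Delta'$.

\begin{thm}\label{thm:match}
Let $S \subset S_\af$ be an irreducible component. The Iwahori--Hecke algebra of $S$, with the parameters $q_H$, is
isomorphic to $\mc H (G',P_{\mf f},\sigma')$ for some $(\mc G',P_{\mf f},\sigma')$ as above. The isomorphism matches
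the standard generators.
\end{thm}
\begin{proof}
By Lemma \ref{lem:param} and (J3), the parameters are positive integral powers of $q$.

Suppose first that $|S| = 2$, with parameters $q^a$ and $q^b$. We recall from \cite[Table II]{LusChe} that the cuspidal
unipotent representation of type $B_{t^2+t}$ or $C_{t^2+t}$ gives the parameter $q^{2t+1}$ in the classical group of
the next rank, for $t \geq 0$. That of type $D_{t^2}$ or ${}^2 D_{t^2}$ gives $q^{2t}$, for $t \geq 1$. We take a
parahoric subgroup whose reductive quotient is isogenous to the product of $GL_1$ and two such groups. It exists in a
symplectic group if $a$ and $b$ are odd, in an odd spin group if one of them is even, and in an even spin group with
unramified discriminant if both are even.

From now on $|S| \geq 3$. We denote the walls of the elements $i \in S$ by $H_i$, and the Coxeter matrix of $S$ by
$(m_{ij})$. All $m_{ij}$ are finite. For $I \subset S$ with $|I| \leq 2$ we put $E_I = \bigcap_{i \in I} H_i$, so
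$E_\emptyset = E$. We abbreviate $\tH_{E_I}$ to $\tH_I$ and $\ms L_{E_I}$ to $\ms L_I$.

\emph{Step 1. Compatible Lusztig series.}
Let $\ms S_i \subset \ms L_i$ be the centralizer of $\ms A$ in $\tH_i$. By Proposition \ref{prop:red}.b it is a maximal
torus. Both $\ms S_i$ and $\ms S_j$ lie in the corresponding torus of $\ms L_{ij}$, so they commute there. For any
$I \subset S$ we can therefore form the connected reductive group
\[
\ms L_I^\flat = \ms D \rtimes \prod\nolimits_{i \in I} \ms S_i .
\]
The actions of $\ms D (k)$ and the $\ms S_i (k)$ on $\tau$ combine to an action of $\ms L_S^\flat (k)$. Indeed, each
defining relation involves at most two indices, and so it holds in some $\ms L_{ij}(k)$.

Fix an irreducible $\ms L_S^\flat (k)$-constituent $\tau^\flat$ of $\tau$ and a pair $(\ms T^\flat,\vartheta^\flat)$
attached to it. For $|I| \leq 2$ we have homomorphisms $\ms L_S^\flat \leftarrow \ms L_I^\flat \to \ms L_I$. Choose an
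irreducible $\ms L_I (k)$-constituent $\tau_I$ of $\tau$ which has an $\ms L_I^\flat (k)$-constituent in common with
$\tau^\flat$. By (J1), applied twice, some pair $(\ms T_I,\vartheta_I)$ attached to $\tau_I$ has the same pullback to
$\ms L_I^\flat$ as $(\ms T^\flat,\vartheta^\flat)$. The map $\ms L_i^\flat \to \ms L_i$ is surjective and its kernel is a
torus. So it is surjective on the $k$-points of corresponding maximal tori. It follows that $\vartheta_{ij}$ extends
$\vartheta_i$ and that $\vartheta_i$ extends $\vartheta_\emptyset$.

Let $\Psi_I$ be the root system of $(\tH_I,\ms T_I,\vartheta_I)$. We obtain Frobenius-equivariant inclusions
$\Psi_\emptyset \subset \Psi_i \subset \Psi_{ij}$. Every $\alpha \in \Psi_I$ gives a linear form $\bar \alpha$ on
$\mf a_L$, namely the weight of its root group. We have $\bar \alpha = 0$ if and only if $\alpha \in \Psi_\emptyset$. A
root $\alpha \in \Psi_{ij}$ lies in $\Psi_i$ if and only if $\bar \alpha$ vanishes on the direction of $H_i$.

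Let $H$ be any wall of $E$ that contains $E_I$. Restrict $\tau_I$ and $\vartheta_I$ to $\ms L_H$. Then
Lemma \ref{lem:param}, (J1) and (J3) give
\begin{equation}\label{eq:relevant}
H \text{ is relevant} \iff H = E_I + \ker \bar \alpha \text{ for some } \alpha \in \Psi_I \setminus \Psi_\emptyset .
\end{equation}
Every hyperplane of the form on the right is a wall, because $\ms H_x$ is a subgroup of $\ms G_x$. Moreover $q_{H_i}$ is
the unipotent parameter for $\Psi_\emptyset \subset \Psi_i$.

\emph{Step 2. Gluing the diagrams.}
Fix a basis $\Delta_\emptyset$ of $\Psi_\emptyset$. Let $\alpha \in \Psi_I \setminus \Psi_\emptyset$. By
\eqref{eq:relevant}, $\bar \alpha$ has a constant sign on the vectors from $E_I$ to the alcove $C$. Using that sign, we
extend the positive system of $\Psi_\emptyset$ to a positive system of $\Psi_I$, with basis $\Delta_I$. The subsystems
$\Psi_\emptyset$ and $\Psi_i$ of $\Psi_{ij}$ are cut out by dominant vectors, so
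$\Delta_\emptyset \subset \Delta_i \subset \Delta_{ij}$. Let $\varphi$ be the product of Frobenius and the element of
$W (\Psi_\emptyset)$ for which $\varphi (\Delta_\emptyset) = \Delta_\emptyset$. It does not change the forms
$\bar \alpha$, so it preserves every $\Delta_I$.

By (J2) and Lemma \ref{lem:param}.a, the space $\mf z$ for $\ms L_I$ has dimension at most $|I|$. Hence
$\Delta_I \setminus \Delta_\emptyset$ consists of at most $|I|$ orbits of $\varphi$. As $H_i$ is relevant,
$O_i = \Delta_i \setminus \Delta_\emptyset$ is exactly one orbit, and
$\Delta_{ij} = \Delta_\emptyset \sqcup O_i \sqcup O_j$. Put
\[
\Delta = \Delta_\emptyset \sqcup \bigsqcup\nolimits_{i \in S} O_i .
\]
Any two elements of $\Delta$ lie in some $\Delta_{ij}$. So the Coxeter diagrams of the $\Delta_{ij}$ glue to a Coxeter
diagram on $\Delta$, with automorphism $\varphi$.

\emph{Step 3. The glued diagram is affine.}
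Let $B$ be the Coxeter bilinear form on $\R^\Delta$. It is $\varphi$-invariant, and it is positive definite on every
$\R^{\Delta_{ij}}$. Project $\sum_{\alpha \in O_i} \alpha$ to the orthogonal complement of $\R^{\Delta_\emptyset}$, and
let $v_i \in \R^{\Delta_i}$ be the unit vector in that direction. It is fixed by $\varphi$. Its coordinates are
nonnegative, because the inverse of the Gram matrix of $\Delta_\emptyset$ has nonnegative entries.

Exactly $m_{ij}$ relevant walls contain $E_{ij}$. By \eqref{eq:relevant}, the reflection group in (J4) for
$\Psi_\emptyset \subset \Psi_{ij}$ is therefore dihedral of order $2 m_{ij}$. The vectors $v_i$ and $v_j$ are the inner
normals of one of its chambers. Hence
\[
B (v_i,v_j) = - \cos (\pi / m_{ij}) .
\]
Since $(m_{ij})$ is an irreducible affine Coxeter matrix, there are $a_i > 0$ such that $\delta = \sum_i a_i v_i$ is
orthogonal to all $v_j$. The vector $\delta$ is also orthogonal to $\Delta_\emptyset$ and fixed by $\varphi$. So
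$B (\delta,\alpha) = 0$ for every $\alpha \in \Delta$.

The coordinates of $\delta$ are nonnegative, and $B (\alpha,\beta) \leq 0$ for $\alpha \neq \beta$. So the support
$\Delta'$ of $\delta$ is a union of connected components of $\Delta$. It contains all the $O_i$. Each component of
$\Delta'$ has a null vector with positive coordinates, hence it is an affine Coxeter diagram \cite[Theorem 4.3]{Kac}. No
such component is contained in the finite diagram $\Delta_\emptyset$. If $O_i$ and $O_j$ lie in different
$\varphi$-orbits of components, then $B (v_i,v_j) = 0$. As $S$ is irreducible, $\varphi$ permutes the components of
$\Delta'$ transitively.

\emph{Step 4. The group $\mc G'$.}
Let $h$ be the number of components of $\Delta'$. Each of them underlies an untwisted affine Dynkin diagram, and every
automorphism of such a Coxeter diagram preserves the arrows. Every automorphism of an untwisted affine Dynkin diagram
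occurs as the Frobenius action for a simply connected absolutely simple group that splits over an unramified extension
\cite[\S 4]{Tit}. We apply this to $\varphi^h$, over the unramified extension of $F$ of degree $h$, and we restrict
scalars to $F$. This gives a group $\mc G'$ whose local index is $(\Delta',\varphi)$, up to the direction of arrows.

Let $P_{\mf f} \subset G'$ correspond to $\Delta' \cap \Delta_\emptyset$, which is a union of components of
$\Delta_\emptyset$. By (J2) it has a cuspidal unipotent representation $\sigma'$. The components of $\Delta$ outside
$\Delta'$ lie in $\Delta_\emptyset$, so they affect neither the parameters nor the relative Weyl groups. Thus the
generators of $\mc H (G',P_{\mf f},\sigma')$ are indexed by the $O_i$. They have Coxeter matrix $(m_{ij})$ by Step 3 and
parameters $q_{H_i}$ by Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
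Take the product of the triples from Theorem \ref{thm:match} over the irreducible components of $S_\af$. If $S_\af$ is
empty, take $\mc G' = 1$. Then $\mc H (G',P_{\mf f},\sigma') \cong \mc H (W_\af,\mathbf q)$. Now apply
Proposition \ref{prop:type} and Theorem \ref{thm:Hecke}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Write $\mc H = \mc H (G,J,\rho)$ and $\mc H' = \mc H (G',P_{\mf f},\sigma')$, with traces normalized by $\mr{tr}(1) = 1$.
By \cite{BHK}, the Plancherel measure of $G$ on $\Irr (G)_{\mf s}$ is $\dim (\rho) / \mr{vol}(J)$ times that of $\mc H$.
The analogous statement holds for $G'$. So $N = \Hom_J (\rho,\pi)$ is a finite-dimensional submodule of $L^2 (\mc H)$.
The $T_\omega$ are orthonormal and act unitarily on $N$. As the matrix coefficients of $N$ are square-summable, $\Omega$
is finite.

The Plancherel decomposition of the trace of $\mc H$ is obtained from that of $\mc H'$ by inducing the modules and
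dividing by $|\Omega|$. By Clifford theory, $N |_{\mc H'}$ is a direct sum of $m_\pi$ conjugates of one irreducible
module $N'$. By Frobenius reciprocity the Plancherel mass of $N$ is $m_\pi / |\Omega|$ times that of $N'$. Translating
back to $G$ and $G'$ gives the formula.
\end{proof}

\begin{thebibliography}{AFMO2}

\bibitem[AFMO1]{AFMO1} J.D. Adler, J. Fintzen, M. Mishra, K. Ohara,
``Structure of Hecke algebras arising from types'', arXiv:2408.07801.

\bibitem[AFMO2]{AFMO2} J.D. Adler, J. Fintzen, M. Mishra, K. Ohara,
``Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms'', arXiv:2408.07805.

\bibitem[Bon]{Bon} C. Bonnaf\'e, \emph{Sur les caract\`eres des groupes r\'eductifs finis \`a centre non
connexe}, Ast\'erisque {\bf 306}, 2006.

\bibitem[BHK]{BHK} C.J. Bushnell, G. Henniart, P.C. Kutzko,
``Types and explicit Plancherel formul\ae\ for reductive $p$-adic groups'', Clay Math. Proc. {\bf 13} (2011).

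\bibitem[BuKu1]{BuKu1} C.J. Bushnell, P.C. Kutzko, ``Smooth representations of reductive $p$-adic groups:
structure theory via types'', Proc. London Math. Soc. {\bf 77} (1998).

\bibitem[BuKu2]{BuKu2} C.J. Bushnell, P.C. Kutzko, ``Semisimple types in $GL_n$'',
Compositio Math. {\bf 119} (1999).

\bibitem[CaEi]{CaEi} H. Cartan, S. Eilenberg, \emph{Homological algebra}, Princeton University Press, 1956.

\bibitem[CGP]{CGP} B. Conrad, O. Gabber, G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed.,
Cambridge University Press, 2015.

\bibitem[CMO]{CMO} T. Crisp, E. Meir, U. Onn, ``A variant of Harish-Chandra functors'', arXiv:1607.04486.

\bibitem[Dat]{Dat} J.-F. Dat, ``Finitude pour les repr\'esentations lisses de groupes $p$-adiques'',
J. Inst. Math. Jussieu {\bf 8} (2009).

\bibitem[FOS]{FOS} Y. Feng, E. Opdam, M. Solleveld, ``On formal degrees of unipotent representations'',
J. Inst. Math. Jussieu {\bf 21} (2022).

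\bibitem[Fin]{Fin} J. Fintzen, ``Types for tame $p$-adic groups'', Ann. of Math. {\bf 193} (2021).

\bibitem[FiKa]{FiKa} J. Fintzen, T. Kaletha, ``Supercuspidal representations and types via double covers
and the Fourier--Weil representation'', arXiv:2611.31396.

\bibitem[GeMa]{GeMa} M. Geck, G. Malle, \emph{The character theory of finite groups of Lie type},
Cambridge University Press, 2020.

\bibitem[Gla]{Gla} G. Glauberman, ``Correspondences of characters for relatively prime operator groups'',
Canad. J. Math. {\bf 20} (1968).

\bibitem[Hei]{Hei} V. Heiermann, ``Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un
groupe r\'eductif $p$-adique: le cas des groupes classiques'', Selecta Math. {\bf 17} (2011).

\bibitem[HoLe]{HoLe} R.B. Howlett, G.I. Lehrer, ``On Harish-Chandra induction and restriction for modules of
Levi subgroups'', J. Algebra {\bf 165} (1994).

\bibitem[Kac]{Kac} V.G. Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

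\bibitem[KaPr]{KaPr} T. Kaletha, G. Prasad, \emph{Bruhat--Tits theory: a new approach},
Cambridge University Press, 2023.

\bibitem[KiYu]{KiYu} J.-L. Kim, J.-K. Yu, ``Construction of tame types'', Progr. Math. {\bf 323} (2017).

\bibitem[KlLe]{KlLe} B. Kleiner, B. Leeb, ``Rigidity of invariant convex sets in symmetric spaces'',
Invent. Math. {\bf 163} (2006).

\bibitem[Lus1]{LusCox} G. Lusztig, ``Coxeter orbits and eigenspaces of Frobenius'', Invent. Math. {\bf 38} (1976).

\bibitem[Lus2]{LusChe} G. Lusztig, \emph{Representations of finite Chevalley groups},
CBMS Regional Conf. Ser. in Math. {\bf 39}, 1978.

\bibitem[Lus3]{LusChar} G. Lusztig, \emph{Characters of reductive groups over a finite field},
Ann. of Math. Studies {\bf 107}, 1984.

\bibitem[Lus4]{LusUni} G. Lusztig, ``Classification of unipotent representations of simple $p$-adic groups'',
Int. Math. Res. Notices (1995); part II, Represent. Theory {\bf 6} (2002).

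\bibitem[Lus5]{LusOpen} G. Lusztig, ``Open problems on Iwahori--Hecke algebras'', 2020.

\bibitem[MeSo]{MeSo} R. Meyer, M. Solleveld, ``Resolutions for representations of reductive $p$-adic groups via
their buildings'', J. Reine Angew. Math. {\bf 647} (2010).

\bibitem[MiSt]{MiSt} M. Miyauchi, S. Stevens, ``Semisimple types for $p$-adic classical groups'',
Math. Ann. {\bf 358} (2014).

\bibitem[Mor]{Mor} L. Morris, ``Tamely ramified intertwining algebras'', Invent. Math. {\bf 114} (1993).

\bibitem[MoPr]{MoPr} A. Moy, G. Prasad, ``Jacquet functors and unrefined minimal $K$-types'',
Comment. Math. Helv. {\bf 71} (1996).

\bibitem[Oha]{Oha} K. Ohara, ``On parameters of Hecke algebras for $p$-adic groups'', preprint, 2025.

\bibitem[S\'eSt]{SeSt} V. S\'echerre, S. Stevens, ``Smooth representations of $GL_m (D)$ VI: semisimple types'',
Int. Math. Res. Notices (2012).

\bibitem[SkYe]{SkYe} D. Skodlerack, S. Ye, ``Semisimple types for quaternionic forms of $p$-adic classical groups
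and compatible beta-extensions'', arXiv:2607.01074.

\bibitem[Sol1]{SolEnd} M. Solleveld, ``Endomorphism algebras and Hecke algebras for reductive $p$-adic groups'',
J. Algebra {\bf 606} (2022).

\bibitem[Sol2]{SolRam} M. Solleveld, ``On unipotent representations of ramified $p$-adic groups'',
Represent. Theory {\bf 27} (2023).

\bibitem[Sol3]{SolPar} M. Solleveld, ``Parameters of Hecke algebras for Bernstein components of $p$-adic groups'',
Indag. Math. {\bf 36} (2025).

\bibitem[SoXu]{SoXu} M. Solleveld, Y. Xu, ``Hecke algebras and local Langlands correspondence for non-singular
depth-zero representations'', arXiv:2411.19846.

\bibitem[Ste]{Ste} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem[Tit]{Tit} J. Tits, ``Reductive groups over local fields'', Proc. Sympos. Pure Math. {\bf 33.1} (1979).

\bibitem[Wei]{Wei} M.H. Weissman, ``An induction theorem for groups acting on trees'', arXiv:1808.08944.

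\end{thebibliography}

\end{document}
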